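\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\usepackage[bookmarks,bookmarksnumbered]{hyperref}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{main}{Theorem}
\newtheorem{mcor}[main]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}

\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\cU}{\mathcal U}
\newcommand{\cX}{\mathcal X}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathrm E}
\newcommand{\bxi}{\boldsymbol\xi}
\newcommand{\bet}{\boldsymbol\eta}
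\newcommand{\otb}{\mathbin{\overline\otimes}}

\begin{document}

\title[Solid von Neumann algebras are $\omega$-solid]
{Solid von Neumann algebras are $\omega$-solid}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every solid von Neumann algebra $N$ is $\omega$-solid: a subalgebra with expectation whose relative commutant in the ultrapower $N^\omega$ is diffuse must be amenable. This was open already for II$_1$ factors. The proof turns a diffuse asymptotic commutant into a diffuse exact commutant. As in Ioana's proof that $C^*(\mathbb F_2\times\mathbb F_2)$ fails the local lifting property, approximate commutation is recorded by vectors in the positive cone of the standard form. Using the expander encoding from the same proof, we also show that the super McDuff property is preserved by elementary equivalence.
\end{abstract}
\maketitle

\section{Introduction and statement of the main results}

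A von Neumann algebra $N$ is \emph{solid} if $A'\cap N$ is amenable for every diffuse subalgebra $A\subset N$ with expectation. Here ``with expectation'' means that $A$ is the range of a faithful normal conditional expectation, which is automatic when $N$ is tracial. Ozawa \cite{Oz04} introduced this property and established it for the von Neumann algebras of hyperbolic groups. Its formulation for general von Neumann algebras appears in \cite{VV07}. Solidity implies that every nonamenable subfactor with expectation is prime, and it has become one of the basic indecomposability properties in the subject.

Fix a free ultrafilter $\omega$ on $\N$. Following \cite{HR15}, we call $N$ \emph{$\omega$-solid} if every subalgebra $Q\subset N$ with expectation such that $Q'\cap N^\omega$ is diffuse is amenable. Taking $Q=A'\cap N$ shows that $\omega$-solid algebras are solid. Free group factors are $\omega$-solid \cite{Oz10}, and so are free Araki--Woods factors \cite{HR15}. The proofs of these facts use the particular structure of the algebras.

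Solidity by itself was known to control the asymptotic commutant of $Q$ \emph{inside $Q$}. By an argument of Popa \cite[Proposition~7]{Oz04}, a nonamenable solid II$_1$ factor cannot have property Gamma. Houdayer and Ueda extended this to algebras of arbitrary type \cite[Theorem~3.1]{HU16}. Whether solidity controls the asymptotic commutant of $Q$ inside $N$, that is, whether it implies $\omega$-solidity, has remained open. The question is recorded for II$_1$ factors as \cite[Problem~44]{KE25}. We answer it affirmatively, in all types.

\begin{main}\label{solid}
Every solid $\sigma$-finite von Neumann algebra is $\omega$-solid.
\end{main}

Theorem~\ref{solid} follows from a statement about arbitrary inclusions. We regard the standard Hilbert space $L^2(N)$ as an $N$-bimodule and write $\xi_\varphi$ for the vector in its positive cone which represents a normal state $\varphi$.

\begin{main}\label{correction}
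Let $N$ be a von Neumann algebra with a faithful normal state $\varphi$. Let $Q\subset N$ be a subalgebra with separable predual which admits a $\varphi$-preserving conditional expectation. If $Q'\cap N^\omega$ is diffuse, then there are diffuse abelian subalgebras $A_n\subset N$ with expectation such that
\[
\lim_{n\rightarrow\infty}\ \sup_{u\in\cU(A_n)}\|u\zeta-\zeta u\|=0,
\qquad\text{for every }\zeta\in\overline{Q\xi_\varphi}.
\]
\end{main}

When $\varphi$ is a trace, the conclusion says that $\|x-\E_{A_n'\cap N}(x)\|_2\rightarrow0$ for every $x\in Q$. Thus $Q$ is approximated by exact commutants of diffuse subalgebras.

We record two consequences. The first says that solidity forces a weak form of spectral gap.

\begin{mcor}\label{gapcor}
Let $N$ be a diffuse solid $\sigma$-finite von Neumann algebra. If $Q\subset N$ is a subalgebra with expectation and with no amenable direct summand, then $Q'\cap N^\omega=Q'\cap N$, and this algebra is atomic.
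\end{mcor}

For example, let a nonamenable countable group $\Gamma$ act ergodically on a tracial von Neumann algebra $B$, preserving the trace. If $B\rtimes\Gamma$ is solid, then Corollary~\ref{gapcor}, applied to $Q=L(\Gamma)$, shows that the action is strongly ergodic. For the abelian case, compare \cite{CI10}.

The second consequence comes from the proof of Theorem~\ref{correction}. We denote by $R$ the hyperfinite II$_1$ factor.

\begin{mcor}\label{tensor}
Let $(N,\tau)$ be a tracial von Neumann algebra and $Q\subset N$ a subalgebra with separable predual. If $Q'\cap N^\omega$ is of type II$_1$, then there is a trace-preserving embedding of $Q\otb R$ into $N$.
\end{mcor}

The proof of Theorem~\ref{correction} turns on the center of an asymptotic commutant. Our last result answers another question about such centers. A II$_1$ factor $M$ with separable predual is \emph{super McDuff} if $M'\cap M^\omega$ is a II$_1$ factor. Goldbring, Jekel, Kunnawalkam Elayavalli and Pi \cite{GJKEP25} showed that a uniform version of this property is preserved by elementary equivalence. Whether the property itself is preserved is asked in \cite[Problem~19]{KE25}.

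\begin{main}\label{super}
Let $M_1$ and $M_2$ be elementarily equivalent II$_1$ factors with separable preduals. If $M_1$ is super McDuff, then so is $M_2$.
\end{main}

In fact, among McDuff factors the property is expressed by one explicit sentence; see Proposition~\ref{sentence}.

\subsection*{Comments on the proofs}
Our proofs share two devices with Ioana's proof that $C^*(\mathbb F_2\times\mathbb F_2)$ fails the local lifting property \cite{Io26}.

A form of the first appears in \cite[Lemma~2.4]{Io26}. There, an approximate representation is recorded by a normal state, and the state by its vector $\xi$ in the positive cone of a standard form. Approximate commutation with a unitary $u$ becomes approximate invariance under $\xi\mapsto u\xi u^*$. No trace on the ambient algebra is required. Ioana uses this translation to show that certain almost commuting families cannot be corrected. We use it to construct a correction. The Fourier estimate and the matrix deformation of \cite{Io26} are not needed here.

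We record the inclusion $Q\subset N$ by a sequence $\bxi$ of vectors in the positive cone of $L^2(N)$. The bounded sequences which asymptotically commute with $\bxi$ form a finite von Neumann algebra $\cD$. The aim is to move $\bxi$ slightly so that it commutes exactly with a diffuse algebra. Cutting $\bxi$ by one almost commuting projection is easy. The difficulty is that this may destroy the approximate commutation with all later projections, so that the procedure cannot be iterated.

We overcome this in two different ways. The minimal central projections of $\cD$ turn out to lie in $N$, so the problem splits into two corners. On the first corner the center of $\cD$ is diffuse. We show that central elements of $\cD$ are represented by elements of $N$ which commute \emph{exactly} with $\cD$. Cutting by these does no harm, and the iteration goes through. On the second corner $\cD$ is of type II$_1$, and we do not cut at all. Any two almost commuting matrix algebras of the same size are almost conjugate by a unitary which almost fixes $\bxi$. Moving $\bxi$ by such unitaries gives a Cauchy sequence, although the products of the unitaries need not converge. Its limit commutes with a copy of $R$.

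The second device, which we take from Ioana's proof, is the encoding of a long list of unitaries by three unitaries, namely a quantum expander pair and one block-diagonal unitary \cite[Section~3.2]{Io26}. It goes back to \cite{Io21}. In a McDuff factor it describes central sequences by a bounded number of parameters, with universal constants. This gives Theorem~\ref{super}.

Section~2 contains the background and the translation into positive vectors. Section~3 treats the center of $\cD$ and the two corrections. Theorems~\ref{solid} and~\ref{correction} and their corollaries are proved in Section~4, and Theorem~\ref{super} in Section~5.

\subsection*{Related work}
The case $Q=N$ of Theorem~\ref{correction} is essentially contained in \cite[Proposition~7]{Oz04} and \cite[Theorem~3.1]{HU16}. The successive cutting in Proposition~\ref{center-case} is Popa's argument from there. The averaging in Lemma~\ref{averaging} follows Haagerup's treatment of the bicentralizer \cite{Ha87}. Proposition~\ref{matrix-case} is an intertwining argument in the tradition of McDuff \cite{Mc70}, and is close in spirit to Gabe's intertwining through reparametrizations for C$^*$-algebras \cite{Ga20}.

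Ioana and Spaas proved that two commuting separable subalgebras of a tracial ultraproduct lift to commuting subalgebras when one of them is amenable \cite[Proposition~C]{IS19}. That result does not provide diffuse lifts, which are what solidity requires. They also showed that the amenability assumption cannot be dropped \cite[Theorem~B]{IS19}.

\subsection*{AI declaration}
The arguments and the text of this paper were produced by an AI system.

\section{Preliminaries}

\subsection{Notation}
All von Neumann algebras are $\sigma$-finite. A subalgebra of a corner $fNf$ is a von Neumann subalgebra with unit $f$. We write $\cU(N)$, $\cZ(N)$ and $(N)_1$ for the unitary group, center and unit ball of $N$. Amenability is used in the form of injectivity.

We need two standard facts. An algebra which contains a diffuse subalgebra with expectation is diffuse. Conversely, a diffuse algebra has a faithful normal state with diffuse centralizer \cite[Lemma~2.1]{HU16}, and hence a diffuse abelian subalgebra with expectation.

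\subsection{Ultrapowers}
Let $\mathcal I_\omega$ be the set of bounded sequences in $N$ which tend to $0$ $*$-strongly along $\omega$. The Ocneanu ultrapower $N^\omega$ is the quotient by $\mathcal I_\omega$ of the largest C$^*$-subalgebra of $\ell^\infty(\N,N)$ containing $\mathcal I_\omega$ as an ideal. It is a von Neumann algebra which contains $N$ with expectation. A faithful normal state $\varphi$ on $N$ induces the faithful normal state $\varphi^\omega((x_n))=\lim_\omega\varphi(x_n)$. We denote its centralizer by $(N^\omega)_{\varphi^\omega}$. If $\varphi$ is a trace, then $N^\omega$ is the usual tracial ultrapower.

\begin{proposition}\label{known}
Let $\varphi$ be a faithful normal state on $N$.
\begin{enumerate}[label=(\arabic*)]
\item \textup{(\cite[Proposition~4.35 and Lemma~4.36]{AH14})} A bounded sequence $(x_n)$ represents an element of $(N^\omega)_{\varphi^\omega}$ if and only if $\lim_\omega\|x_n\varphi-\varphi x_n\|=0$.
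\item \textup{(\cite[Theorem~2.3]{HR15})} Let $Q\subset N$ admit a $\varphi$-preserving conditional expectation. Let $z$ be the largest central projection of $Q'\cap N^\omega$ such that $(Q'\cap N^\omega)z$ is atomic. Then $z\in\cZ(Q'\cap N)$ and $(Q'\cap N^\omega)z=(Q'\cap N)z$. Moreover, $\big(Q'\cap(N^\omega)_{\varphi^\omega}\big)(1-z)$ is diffuse.
\end{enumerate}
\end{proposition}

If $f\in N$ is a projection, then every unitary of $fN^\omega f$ is an exponential, so it is represented by unitaries of $fNf$. For projections we use the following version of this remark.

\begin{lemma}\label{lift}
Let $z_1,\ldots,z_m\in N^\omega$ be projections whose sum is a projection $f\in N$. Suppose that self-adjoint elements $y_n\in fNf$ represent $\sum_jjz_j$. Then there are spectral projections $p_{1,n},\ldots,p_{m,n}$ of $y_n$ in $fNf$, with sum $f$, such that $(p_{j,n})_n$ represents $z_j$.
\end{lemma}

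\begin{proof}
Partition $\R$ into intervals $I_1,\ldots,I_m$ with $j$ in the interior of $I_j$. Put $p_{j,n}=1_{I_j}(y_n)$, with functional calculus taken in $fNf$. Choose continuous functions $g_-\leq1_{I_j}\leq g_+$ which agree on $\{1,\ldots,m\}$. Both sequences $(g_\pm(y_n))$ represent $z_j$. Since $0\leq p_{j,n}-g_-(y_n)\leq g_+(y_n)-g_-(y_n)$, so does $(p_{j,n})_n$.
\end{proof}

\subsection{Standard forms and positive vectors}
Let $(N,\cH,J,\cP)$ be the standard form of $N$ \cite{Ha75}. We put $x\zeta y=xJy^*J\zeta$, so that $J(x\zeta y)=y^*(J\zeta)x^*$. The cone $\cP$ is closed and convex, is fixed pointwise by $J$, and satisfies $x\cP x^*\subset\cP$ for $x\in N$. Every $\psi\in N_*^+$ is the vector functional of a unique $\xi_\psi\in\cP$, and
\begin{equation}\label{cone}
\|\xi_\psi-\xi_{\psi'}\|^2\leq\|\psi-\psi'\|,
\qquad
\xi_{u\psi u^*}=u\xi_\psi u^*\quad(u\in\cU(N)).
\end{equation}

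We say that $x\in N$ \emph{commutes} with $\zeta\in\cH$ if $x\zeta=\zeta x$. The \emph{support} of $\eta\in\cP$ is the projection $e\in N$ onto $\overline{\eta N}$. It satisfies $e\eta=\eta=\eta e$, and $\psi=\langle\,\cdot\,\eta,\eta\rangle$ is faithful on $eNe$.

Suppose that $b\in N$ commutes with $\eta$. Applying $J$ shows that $b^*$ does too, so $b$ commutes with $e$. Moreover, for $x\in N$,
\[
\psi(bx)=\langle x\eta,\eta b^*\rangle=\langle x\eta b,\eta\rangle=\psi(xb).
\]
Hence a subalgebra of $eNe$ which commutes with $\eta$ lies in the centralizer of $\psi$. By Takesaki's theorem, it is with expectation in $eNe$.

\subsection{Asymptotic commutation in terms of positive vectors}

\begin{notation}\label{setup}
Let $Q\subset N$ and $\varphi$ be as in the first two sentences of Theorem~\ref{correction}.
\begin{enumerate}[label=(\arabic*)]
\item Put $\cD=Q'\cap(N^\omega)_{\varphi^\omega}$. This is a von Neumann algebra with the faithful normal trace $\tau=\varphi^\omega|_{\cD}$.
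\item Choose a $*$-strongly dense sequence $(q_i)_{i\geq0}$ in $(Q)_1$ with $q_0=1$. Put $\xi_i=q_i\xi_\varphi q_i^*\in\cP$. In particular, $\xi_0=\xi_\varphi$.
\item Let $\cX$ be the Banach space of sequences $\boldsymbol\zeta=(\zeta_i)_{i\geq0}$ in $\cH$ with $\|\boldsymbol\zeta\|=\sum_i2^{-i}\|\zeta_i\|<\infty$. It is an $N$-bimodule under the coordinatewise actions, and $\bxi=(\xi_i)\in\cX$.
\item For $x\in N$, put $d(x)=\|x\bxi-\bxi x\|$.
\end{enumerate}
\end{notation}

Since $J\xi_i=\xi_i$, we have $d(x^*)=d(x)$. Also, $d(xy)\leq d(x)+d(y)$ for $x,y\in(N)_1$.

The algebra $Q$ is invariant under the modular group of $\varphi$, so $J$ preserves $\overline{Q\xi_0}$. Therefore $\xi_i=q_iJq_i\xi_0\in\overline{Q\xi_0}$. By polarization, every $q\xi_0$ with $q\in Q$ is a linear combination of vectors $y\xi_0y^*$ with $y\in Q$. Thus
\begin{equation}\label{span}
\overline{\operatorname{span}}\{\xi_i\mid i\geq0\}=\overline{Q\xi_0}.
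\end{equation}

\begin{lemma}\label{translate}
A bounded sequence $(x_n)$ in $N$ represents an element of $\cD$ if and only if $\lim_\omega d(x_n)=0$.
\end{lemma}

\begin{proof}
We first show that $(x_n)$ represents an element of $(N^\omega)_{\varphi^\omega}$ if and only if
\begin{equation}\label{centralizer}
\lim_\omega\|x_n\xi_0-\xi_0x_n\|=0.
\end{equation}
Sufficiency follows from Proposition~\ref{known}(1) and $\|x\varphi-\varphi x\|\leq2\|x\xi_0-\xi_0x\|$. For sequences of unitaries, necessity follows from Proposition~\ref{known}(1) and \eqref{cone}. Modulo $\mathcal I_\omega$, any sequence representing an element of the centralizer is a linear combination of such sequences. This proves necessity in general.

Now assume \eqref{centralizer}. For $q\in Q$, we have
\[
x_n(q\xi_0)-(q\xi_0)x_n=[x_n,q]\xi_0+q(x_n\xi_0-\xi_0x_n).
\]
Since $\varphi^\omega$ is faithful, the class of $(x_n)$ commutes with $q$ exactly when the left side tends to $0$ along $\omega$. The lemma follows from \eqref{span}.
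\end{proof}

\subsection{Quantum expanders}
The following consequence of Hastings' theorem \cite{Has07} is used only in Section~5.

\begin{proposition}[{\cite[Lemma~4.3]{Io21}, \cite[Proposition~2.3]{Io26}}]\label{expander}
There is $\kappa>0$ with the following property. For every $m\in\N$, there are $c_1,c_2\in\cU(\mathbb M_m(\C))$ such that, for every tracial von Neumann algebra $P$ and every $x\in P\otimes\mathbb M_m(\C)$,
\[
\|x-\E_P(x)\|_2\leq\kappa\big(\|[1\otimes c_1,x]\|_2+\|[1\otimes c_2,x]\|_2\big).
\]
\end{proposition}

\section{The construction of exact commutants}

In this section we keep Notation~\ref{setup} and assume that $\cD$ is diffuse. Since $\cD$ is with expectation in $N^\omega$, the algebra $N^\omega$ is diffuse. A minimal projection of $N$ would be minimal in $N^\omega$, so $N$ is diffuse as well.

\subsection{The center of the asymptotic commutant}
For $x\in N$ and $\delta>0$, put
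\[
\beta_\delta(x)=\sup\{\|(uxu^*-x)\xi_0\|\mid u\in\cU(N),\ d(u)<\delta\}.
\]

\begin{lemma}\label{uniform}
An element $x=(x_n)\in\cD$ belongs to $\cZ(\cD)$ if and only if
\[
\lim_{\delta\rightarrow0}\lim_{n\rightarrow\omega}\beta_\delta(x_n)=0.
\]
\end{lemma}

\begin{proof}
If the limit is $0$, then $x$ commutes with every unitary of $\cD$, by Lemma~\ref{translate}.

Suppose that the limit is larger than some $c>0$. The sets
\[
W_k=\{n\geq k\mid\beta_{1/k}(x_n)>c\}
\]
belong to $\omega$, decrease, and have empty intersection. For $n\in W_k\setminus W_{k+1}$, choose $u_n\in\cU(N)$ with $d(u_n)<1/k$ and $\|(u_nx_nu_n^*-x_n)\xi_0\|>c$. For $n\notin W_1$, put $u_n=1$. Then $(u_n)$ represents a unitary of $\cD$ which does not commute with $x$.
\end{proof}

\begin{lemma}\label{atoms}
Every minimal projection of $\cZ(\cD)$ belongs to $N$.
\end{lemma}

\begin{proof}
Represent such a projection $z$ by projections $z_n\in N$, and let $a\in N$ be their weak limit along $\omega$. Then $\varphi(a^2)\geq\varphi(a)^2=\tau(z)^2>0$. Put $\gamma_k=\lim_{m\rightarrow\omega}\beta_{1/k}(z_m)$. By Lemma~\ref{uniform}, $\gamma_k\rightarrow0$.

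Fix $n$. The following conditions hold for all $m$ in a set belonging to $\omega$:
\begin{gather*}
d(z_m)<\tfrac1n,\qquad
|\varphi(z_nz_m)-\varphi(z_na)|<\tfrac1n,\\
\beta_{1/k}(z_m)<\gamma_k+\tfrac1n\quad(1\leq k\leq n).
\end{gather*}
Choose one such $m=m(n)$. By Lemmas~\ref{translate} and~\ref{uniform}, the sequence $(z_{m(n)})_n$ represents a projection $z'\in\cZ(\cD)$. Moreover,
\[
\tau(zz')=\lim_\omega\varphi(z_na)=\varphi(a^2)>0.
\]
Minimality gives $zz'=z$, and hence $\tau(z)=\varphi(a^2)$. Consequently,
\[
\varphi^\omega((z-a)^2)=\tau(z)-2\varphi(a^2)+\varphi(a^2)=0.
\]
Thus $z=a\in N$.
\end{proof}

Let $\widetilde Q=\cD'\cap N$ be the algebra of elements of $N$ which commute with $\cD$ inside $N^\omega$.

\begin{lemma}\label{averaging}
Every self-adjoint element of $\cZ(\cD)$ is represented by a sequence of self-adjoint elements of $\widetilde Q$.
\end{lemma}

\begin{proof}
Let $x=x^*\in N$. Denote by $C_\delta$ the weakly closed convex hull of
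\[
\{uxu^*\mid u\in\cU(N),\ d(u)<\delta\},
\]
and put $C=\bigcap_{\delta>0}C_\delta$. This is a weakly compact convex set containing $x$. Let $y\in C$ be the unique element which minimizes $\|y\xi_0\|$. Then
\begin{equation}\label{near}
y=y^*,\qquad\|y\|\leq\|x\|,\qquad
\|(y-x)\xi_0\|\leq\beta_\delta(x)\quad\text{for every }\delta>0.
\end{equation}

We claim that $y\in\widetilde Q$. Let $u\in\cU(\cD)$ be represented by unitaries $u_n$, and let $y'$ be the weak limit of $u_nyu_n^*$ along $\omega$. If $d(u_n)<\delta/2$, then $u_nC_{\delta/2}u_n^*\subset C_\delta$. Hence $y'\in C$. Since $\lim_\omega\|u_n^*\xi_0-\xi_0u_n^*\|=0$, we also have
\[
\|y'\xi_0\|\leq\lim_\omega\|u_nyu_n^*\xi_0\|
=\lim_\omega\|u_ny\xi_0u_n^*\|=\|y\xi_0\|.
\]
It follows that $y'=y$. So the vectors $u_nyu_n^*\xi_0$ converge weakly to $y\xi_0$, and their norms converge to $\|y\xi_0\|$. They therefore converge in norm. This means that $uyu^*=y$ in $N^\omega$, and proves the claim.

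Now let a self-adjoint element of $\cZ(\cD)$ be represented by self-adjoint elements $x_n$. Apply the above to each $x_n$ to obtain $y_n\in\widetilde Q$. By \eqref{near} and Lemma~\ref{uniform}, $\lim_\omega\|(y_n-x_n)\xi_0\|=0$. As $y_n-x_n$ is self-adjoint and bounded, $(y_n-x_n)\in\mathcal I_\omega$.
\end{proof}

\subsection{Correcting the positive vectors}
By Lemma~\ref{translate}, a projection $f\in N\cap\cZ(\cD)$ satisfies $f\bxi=\bxi f$.

\begin{definition}
A nonzero projection $f\in N\cap\cZ(\cD)$ is \emph{correctable} if, for every $\eps>0$, there is a diffuse abelian subalgebra $A\subset fNf$ with expectation such that $d(u)\leq\eps$ for all $u\in\cU(A)$.
\end{definition}

The vectors constructed below need not have full support. The next lemma shows that this causes no difficulty.

\begin{lemma}\label{support}
Let $f\in N\cap\cZ(\cD)$ be a nonzero projection. Suppose that for every $\eps>0$ there is $\bet=(\eta_i)\in f\cX f$ with the following properties:
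\begin{enumerate}[label=(\arabic*)]
\item $\eta_0\in\cP$ and $\|\bet-f\bxi\|\leq\eps$;
\item if $e$ is the support of $\eta_0$, then some diffuse abelian subalgebra $B\subset eNe$ commutes with $e\bet e$.
\end{enumerate}
Then $f$ is correctable.
\end{lemma}

\begin{proof}
We have $e\leq f$. Since $B$ commutes with $e\eta_0e=\eta_0$, it is with expectation in $eNe$. If $e=f$, put $A=B$. Otherwise, choose a diffuse abelian subalgebra $B_1\subset(f-e)N(f-e)$ with expectation, and put $A=B\oplus B_1$. Then $A\subset fNf$ is diffuse, abelian and with expectation, and it commutes with $e\bet e$. For $u\in\cU(A)$, we get
\[
d(u)\leq2\|f\bxi-e\bet e\|
\leq2\eps+2\|f\bxi f-e\bxi e\|
\leq2\eps+4\|(f-e)\bxi\|.
\]
Finally, $\|(f-e)\xi_0\|=\|(f-e)(f\xi_0-\eta_0)\|\leq\eps$. Since $\xi_0$ is separating, the projections $f-e$ tend to $0$ strongly as $\eps\rightarrow0$. Hence $\|(f-e)\bxi\|\rightarrow0$.
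\end{proof}

\begin{proposition}\label{center-case}
Let $f\in N\cap\cZ(\cD)$ be a nonzero projection such that $\cZ(\cD)f$ is diffuse. Then $f$ is correctable.
\end{proposition}

\begin{proof}
Fix $\eps>0$ and note that $f\in\widetilde Q$. For a finite-dimensional abelian subalgebra $B\subset fNf$, put $\Pi_B(\zeta)=\sum_pp\zeta p$, where $p$ runs over the minimal projections of $B$. This is an orthogonal projection on $\cH$ which preserves $\cP$. We let it act coordinatewise on $\cX$.

We construct finite-dimensional abelian subalgebras
\[
\C f=B_0\subset B_1\subset B_2\subset\cdots\subset f\widetilde Qf
\]
such that, for $k\geq1$ and every minimal projection $p$ of $B_k$,
\begin{equation}\label{induction}
\varphi(p)\leq2^{-k},\qquad
\|\Pi_{B_k}(\bxi)-\Pi_{B_{k-1}}(\bxi)\|\leq2^{-k}\eps.
\end{equation}

Suppose that $B_{k-1}$ is given. Write $f=z_1+\cdots+z_m$ with projections $z_j\in\cZ(\cD)$ of trace less than $2^{-k}$. By Lemma~\ref{averaging}, $z=\sum_jjz_j$ is represented by self-adjoint elements $y_n\in\widetilde Q$. Each minimal projection $p$ of $B_{k-1}$ lies in $\widetilde Q$, so it commutes with $z$. Hence $z$ is also represented by the elements $\sum_ppy_np\in B_{k-1}'\cap f\widetilde Qf$.

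Apply Lemma~\ref{lift} to these elements. By Lemma~\ref{translate}, a suitable index $n$ gives projections $p_1,\ldots,p_m\in B_{k-1}'\cap f\widetilde Qf$ with
\[
\sum_jp_j=f,\qquad\varphi(p_j)\leq2^{-k},\qquad\sum_jd(p_j)\leq2^{-k}\eps.
\]
Let $B_k$ be generated by $B_{k-1}$ and $p_1,\ldots,p_m$. Then \eqref{induction} follows from the identity
\[
\Pi_{B_k}(\bxi)-\Pi_{B_{k-1}}(\bxi)
=\Pi_{B_{k-1}}\Big(\sum_jp_j(\bxi p_j-p_j\bxi)\Big).
\]

By \eqref{induction}, the limit $\bet=\lim_k\Pi_{B_k}(\bxi)\in f\cX f$ exists. It satisfies $\eta_0\in\cP$ and $\|\bet-f\bxi\|\leq\eps$. It commutes with every $B_k$, and hence with the abelian von Neumann algebra $B_\infty$ which they generate. In particular, the support $e$ of $\eta_0$ commutes with $B_\infty$, and $B=B_\infty e$ commutes with $e\bet e$.

If $p$ is a minimal projection of $B_k$, then
\[
\|p\eta_0\|^2=\lim_l\|\Pi_{B_l}(p\xi_0)\|^2\leq\varphi(p)\leq2^{-k}.
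\]
The vector functional of $\eta_0$ is faithful on $B$, so $B$ is diffuse. Lemma~\ref{support} now applies.
\end{proof}

\begin{proposition}\label{matrix-case}
Let $f\in N\cap\cZ(\cD)$ be a nonzero projection such that $\cD f$ is of type II$_1$. Then $f$ is correctable.
\end{proposition}

\begin{proof}
Recall that $\mathbb M_{2^k}(\C)$ is the universal C$^*$-algebra generated by $2k$ pairwise anticommuting self-adjoint unitaries. A \emph{$(k,\delta)$-system} is a tuple $(s_1,\ldots,s_{2k})$ of self-adjoint contractions in $fNf$ such that
\[
d(s_i)<\delta,\qquad
\|(s_is_j+s_js_i-2\delta_{ij}f)\xi_0\|<\delta,
\qquad1\leq i,j\leq2k,
\]
where $\delta_{ij}$ is the Kronecker symbol. Since $\cD f$ contains a unital copy of $\mathbb M_{2^k}(\C)$, such systems exist for all $k$ and $\delta$.

\smallskip
\noindent\emph{Step 1. Any two systems are almost conjugate.}
We claim that for every $k$ and $\gamma>0$ there is $\delta(k,\gamma)>0$ with the following property. For any two $(k,\delta(k,\gamma))$-systems $(s_i)$ and $(s_i')$, there is $w\in\cU(fNf)$ such that
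\begin{equation}\label{conjugate}
d(w)<\gamma,\qquad\|(ws_i'w^*-s_i)\xi_0\|<\gamma,\qquad1\leq i\leq2k.
\end{equation}
Otherwise, choose for each $n$ two $(k,1/n)$-systems for which there is no such $w$. By Lemma~\ref{translate}, these define two unital embeddings of $\mathbb M_{2^k}(\C)$ into $\cD f$. Two such embeddings into a finite von Neumann algebra are unitarily conjugate. Represent a conjugating unitary of $\cD f$ by unitaries $w_n\in fNf$. Then $w_n$ satisfies \eqref{conjugate} for all $n$ in a set belonging to $\omega$, a contradiction.

\smallskip
\noindent\emph{Step 2. A Cauchy sequence of positive vectors.}
Fix $\eps>0$ and put $\eps_k=2^{-k}\eps$. Choose a decreasing sequence with $0<\delta_k\leq\min\{\eps_k,\delta(k,\eps_k)\}$, and for each $k\geq1$ a $(k,\delta_k)$-system $(s_i^{(k)})$. The first $2k$ members of $(s_i^{(k+1)})$ also form a $(k,\delta_k)$-system. By Step~1, there is $w_k\in\cU(fNf)$ with
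\[
d(w_k)<\eps_k,\qquad
\|(w_ks_i^{(k+1)}w_k^*-s_i^{(k)})\xi_0\|<\eps_k,\qquad1\leq i\leq2k.
\]
Put $v_1=f$ and $v_{k+1}=v_kw_k$, and define
\[
\bxi^{(k)}=v_k\bxi v_k^*,\qquad t_i^{(k)}=v_ks_i^{(k)}v_k^*.
\]
Then $\|\bxi^{(k+1)}-\bxi^{(k)}\|=d(w_k)<\eps_k$. Hence $\bxi^{(k)}$ converges to some $\bet\in f\cX f$, and $\|\bet-\bxi^{(k)}\|\leq2\eps_k$. In particular, $\|\bet-f\bxi\|\leq\eps$. Also, $\eta_0\in\cP$ and $\|\eta_0\|^2=\varphi(f)>0$.

Conjugating the defining inequalities of the systems by $v_k$ gives, for fixed $i,j$ and $k\rightarrow\infty$,
\begin{gather}
\|t_i^{(k)}\bet-\bet t_i^{(k)}\|\longrightarrow0,\label{limit-commute}\\
\|(t_i^{(k)}t_j^{(k)}+t_j^{(k)}t_i^{(k)}-2\delta_{ij}f)\eta_0\|\longrightarrow0.\label{limit-relation}
\end{gather}
The choice of $w_k$ gives $\|(t_i^{(k+1)}-t_i^{(k)})\xi_0^{(k)}\|<\eps_k$. Therefore
\begin{equation}\label{cauchy}
\|(t_i^{(k+1)}-t_i^{(k)})\eta_0\|\leq5\eps_k,\qquad1\leq i\leq2k.
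\end{equation}

\smallskip
\noindent\emph{Step 3. The limiting operators.}
Let $e\leq f$ be the support of $\eta_0$. By \eqref{cauchy}, the contractions $t_i^{(k)}$ converge pointwise on $\eta_0N$. Hence $t_i^{(k)}e$ converges strongly to some $t_i\in Ne$. By \eqref{limit-commute},
\[
t_i\eta_0=\lim_k\eta_0t_i^{(k)}\in e\cH.
\]
Thus $t_i$ maps $\eta_0N$ into $e\cH$, so $t_i\in eNe$. Being the strong limit of $et_i^{(k)}e$, it is self-adjoint.

Since $t_j=et_j$, the products $t_i^{(k)}t_j^{(k)}e$ converge strongly to $t_it_j$. The vector $\eta_0$ is separating for $eNe$, so \eqref{limit-relation} yields
\begin{equation}\label{clifford}
t_it_j+t_jt_i=2\delta_{ij}e,\qquad i,j\geq1.
\end{equation}
Both $et_i^{(k)}$ and $t_i^{(k)}e$ converge weakly to $t_i$. Multiply \eqref{limit-commute} by $e$ on both sides and take weak limits in each coordinate. This shows that $t_i$ commutes with $e\bet e$.

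\smallskip
\noindent\emph{Step 4. The diffuse algebra.}
Let $R_0\subset eNe$ be the von Neumann algebra generated by the $t_i$. It commutes with $e\bet e$. In particular, the vector functional of $\eta_0$ is a faithful normal trace on $R_0$. By \eqref{clifford}, $R_0$ is generated by an increasing sequence of unital copies of $\mathbb M_{2^k}(\C)$. Hence $R_0\cong R$. Any maximal abelian subalgebra $B\subset R_0$ is diffuse, and Lemma~\ref{support} applies.
\end{proof}

\section{Proofs of Theorems~\ref{solid} and~\ref{correction}}

\begin{proof}[Proof of Theorem~\ref{correction}]
By Proposition~\ref{known}(2), the algebra $\cD$ is diffuse. Let $r$ be the sum of the minimal projections of $\cZ(\cD)$. By Lemma~\ref{atoms}, $r\in N$. The algebra $\cD r$ is a direct sum of diffuse finite factors, so it is of type II$_1$. The algebra $\cZ(\cD)(1-r)$ has no minimal projections. By Propositions~\ref{matrix-case} and~\ref{center-case}, each of $r$ and $1-r$ is either zero or correctable.

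Taking direct sums, we obtain diffuse abelian subalgebras $A_n\subset N$ with expectation such that $d(u)\leq1/n$ for every $u\in\cU(A_n)$. The conclusion therefore holds for each $\zeta=\xi_i$. By \eqref{span}, it holds for every $\zeta\in\overline{Q\xi_\varphi}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{solid}]
Let $N$ be solid. Let $Q\subset N$ be a subalgebra with a faithful normal conditional expectation $\E_Q$, and suppose that $Q'\cap N^\omega$ is diffuse. Choose a faithful normal state $\varphi=\varphi\circ\E_Q$, and put $\xi_0=\xi_\varphi$.

Assume first that $Q$ has separable predual, and let $A_n$ be given by Theorem~\ref{correction}. Averaging $uxu^*$ against an invariant mean on the abelian group $\cU(A_n)$ defines a unital completely positive map $\Phi_n:N\rightarrow A_n'\cap N$. For $x\in Q$ and $u\in\cU(A_n)$, we have
\[
\|(uxu^*-x)\xi_0\|\leq\|x\|\,\|u^*\xi_0-\xi_0u^*\|+\|u(x\xi_0)u^*-x\xi_0\|.
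\]
The right side tends to $0$ as $n\rightarrow\infty$, uniformly in $u$. Hence $\Phi_n(x)\xi_0\rightarrow x\xi_0$, and so $\Phi_n(x)\rightarrow x$ strongly.

Since $N$ is solid, $A_n'\cap N$ is injective. Thus $\Phi_n$ extends to a unital completely positive map $\Psi_n:\mathbb B(\cH)\rightarrow A_n'\cap N$. The pointwise ultraweak limit of $\E_Q\circ\Psi_n$ along $\omega$ is a unital completely positive map $\mathbb B(\cH)\rightarrow Q$. It is the identity on $Q$, because $\E_Q$ is normal. Therefore $Q$ is injective.

In general, $Q$ is the directed union of its subalgebras $Q_0$ which have separable predual and are invariant under the modular group of $\varphi$. Each $Q_0'\cap N^\omega$ contains $Q'\cap N^\omega$ with expectation, so it is diffuse. By the first part, every $Q_0$ is injective. Injectivity passes to the von Neumann algebra generated by an increasing net, so $Q$ is injective.
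\end{proof}

\begin{proof}[Proof of Corollary~\ref{gapcor}]
Choose $\varphi$ as above, and let $z\in\cZ(Q'\cap N)$ be the projection from Proposition~\ref{known}(2). The modular group of $\varphi^\omega$ preserves $Q'\cap N^\omega$, so it fixes $z$. Hence $Q_1=Q(1-z)\oplus\C z$ is with expectation in $N$. Moreover,
\[
Q_1'\cap N^\omega=(Q'\cap N^\omega)(1-z)\oplus zN^\omega z
\]
is diffuse. By Theorem~\ref{solid}, $Q(1-z)$ is amenable. This algebra is isomorphic to a direct summand of $Q$, so $z=1$. The conclusion now follows from Proposition~\ref{known}(2).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{tensor}]
Take $\varphi=\tau$, so that $\cD=Q'\cap N^\omega$, and run the proof of Proposition~\ref{matrix-case} with $f=1$. The vector $\xi_0$ commutes with $N$. Hence $\eta_0=\xi_0$ and $e=1$.

By \eqref{span}, the limit $\theta(x)=\lim_kv_kxv_k^*$ exists in $\|\cdot\|_2$ for every $x\in Q$. It defines a trace-preserving embedding $\theta:Q\rightarrow N$. The vectors $\eta_i$ span a dense subspace of $L^2(\theta(Q))$, so $\theta(Q)$ commutes with $R_0\cong R$. Since $R_0$ is a factor, $\tau(\theta(x)y)=\tau(x)\tau(y)$ for $x\in Q$ and $y\in R_0$. Thus $\theta(Q)$ and $R_0$ generate a copy of $Q\otb R$ with the product trace.
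\end{proof}

\section{Proof of Theorem~\ref{super}}

Throughout this section, $M$ is a McDuff II$_1$ factor with separable predual. Thus $M\cong M\otb R$, and $M'\cap M^\omega$ is of type II$_1$ \cite{Mc70}. For $b=(b_1,b_2,b_3)\in\cU(M)^3$, put
\[
D_b(x)=\sum_{i=1}^3\|[b_i,x]\|_2.
\]
Let $K=3\kappa+1$, where $\kappa$ is the constant from Proposition~\ref{expander}.

The next lemma adapts the encoding and the first localization step of \cite[Section~3.2 and Proposition~4.1]{Io26}. The finite groups used there are replaced by a long random walk. The point is that $K$ depends on neither $F$ nor $\delta$.

\begin{lemma}\label{encoding}
For every finite set $F\subset\cU(M)$ and $\delta>0$, there is $b\in\cU(M)^3$ with the following property. For every $x\in(M)_1$ there is $x'\in(M)_1$ such that
\[
\|x-x'\|_2\leq KD_b(x),\qquad\|[g,x']\|_2\leq\delta\quad(g\in F).
\]
\end{lemma}

\begin{proof}
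We may assume that $F\neq\emptyset$. Since $M\cong M\otb R$, the set $F$ can be approximated in $\|\cdot\|_2$ by unitaries commuting with a unital copy of $R$. Perturbing $F$ by at most $\delta/4$ and then halving $\delta$, we may assume that $F$ itself commutes with such a copy.

Consider the operator on $L^2(M)$ given by
\begin{align*}
T&=\frac12+\frac1{4|F|}\sum_{g\in F}\big(\Ad(g)+\Ad(g^*)\big)\\
&=1-\frac1{4|F|}\sum_{g\in F}(1-\Ad(g))^*(1-\Ad(g)).
\end{align*}
It satisfies $0\leq T\leq1$ and preserves $(M)_1$. Choose $L\in\N$ with $4|F|/(2L+1)\leq\delta^2$. Since $(1-s)s^{2L}\leq1/(2L+1)$ on $[0,1]$, every $y\in(M)_1$ satisfies
\begin{equation}\label{walk}
\sum_{g\in F}\|[g,T^Ly]\|_2^2=4|F|\,\langle(1-T)T^{2L}y,y\rangle\leq\delta^2.
\end{equation}

Write $T^L=\frac1m\sum_{j=1}^m\Ad(V_j)$, where $m=(4|F|)^L$ and the $V_j$ lie in the group generated by $F$. The copy of $R$ contains a unital copy of $\mathbb M_m(\C)$. Hence $M=P\otimes\mathbb M_m(\C)$ with $F\subset P$. Let $(e_{ij})$ be matrix units for the second factor, take $c_1,c_2$ from Proposition~\ref{expander}, and define
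\[
b_1=1\otimes c_1,\qquad b_2=1\otimes c_2,\qquad b_3=\sum_{j=1}^mV_j\otimes e_{jj}.
\]

Given $x\in(M)_1$, put $y=\E_P(x)$ and $x'=T^Ly$. The commutator bound for $x'$ follows from \eqref{walk}. By convexity,
\[
\|y-x'\|_2^2\leq\frac1m\sum_{j=1}^m\|[V_j,y]\|_2^2=\|[b_3,y]\|_2^2.
\]
Therefore $\|x-x'\|_2\leq3\|x-y\|_2+\|[b_3,x]\|_2\leq KD_b(x)$.
\end{proof}

Define
\[
\sigma(M)=\sup_a\inf_b\sup_x\inf_u\,
\max\big\{D_a(u),\ \|x-\tau(x)\|_2-\|[u,x]\|_2-3KD_b(x)\big\},
\]
where $a,b\in\cU(M)^3$, $x\in(M)_1$ and $u\in\cU(M)$.

\begin{proposition}\label{sentence}
The factor $M$ is super McDuff if and only if $\sigma(M)=0$.
\end{proposition}

\begin{proof}
Fix increasing finite sets $F_k\subset\cU(M)$ whose union is $\|\cdot\|_2$-dense in $\cU(M)$.

Assume that $M'\cap M^\omega$ is a factor. Let $a\in\cU(M)^3$ and $\eps>0$. We claim that there is $k$ with the following property. If $x'\in(M)_1$ and $\|[g,x']\|_2\leq1/k$ for all $g\in F_k$, then some $u\in\cU(M)$ satisfies
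\begin{equation}\label{witness}
D_a(u)<\eps,\qquad\|x'-\tau(x')\|_2<\|[u,x']\|_2+\eps.
\end{equation}
Otherwise, counterexamples $x_k'$ define an element $y=(x_k')\in M'\cap M^\omega$. As this algebra is a factor, $\tau(y)$ lies in the $\|\cdot\|_2$-closed convex hull of the conjugates of $y$ by its unitaries. Hence there is a unitary $u=(u_k)\in M'\cap M^\omega$ with $\|y-\tau(y)\|_2<\|[u,y]\|_2+\eps$. Then $u_k$ and $x_k'$ satisfy \eqref{witness} for some $k$, a contradiction.

Let $b$ be given by Lemma~\ref{encoding} for $(F_k,1/k)$. For $x\in(M)_1$, choose $x'$ as in that lemma and $u$ as in \eqref{witness}. Then
\[
\|x-\tau(x)\|_2\leq\|[u,x]\|_2+3\|x-x'\|_2+\eps
\leq\|[u,x]\|_2+3KD_b(x)+\eps.
\]
Thus $\sigma(M)=0$.

Conversely, assume that $\sigma(M)=0$. Let $x=(x_n)\in\cZ(M'\cap M^\omega)$, with $x_n\in(M)_1$. Fix $k$, and let $a$ be the triple given by Lemma~\ref{encoding} for $(F_k,1/k)$. Since $\sigma(M)=0$, there are a triple $b$ and unitaries $u_{k,n}$ such that, for every $n$,
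\[
D_a(u_{k,n})<\frac1k,\qquad
\|x_n-\tau(x_n)\|_2\leq\|[u_{k,n},x_n]\|_2+3KD_b(x_n)+\frac1k.
\]
By the choice of $a$, there are $y_{k,n}\in(M)_1$ with
\[
\|u_{k,n}-y_{k,n}\|_2\leq\frac Kk,\qquad
\|[g,y_{k,n}]\|_2\leq\frac1k\quad(g\in F_k).
\]
The triple $b$ does not depend on $n$, so $\lim_\omega D_b(x_n)=0$. Hence there is $W_k\in\omega$ such that
\[
\|x_n-\tau(x_n)\|_2\leq\|[y_{k,n},x_n]\|_2+\frac{2K+2}k,\qquad n\in W_k.
\]

We may assume that the sets $W_k$ decrease and have empty intersection. Put $y_n=y_{k,n}$ for $n\in W_k\setminus W_{k+1}$, and $y_n=1$ for $n\notin W_1$. Then $y=(y_n)\in M'\cap M^\omega$ and $\|x-\tau(x)\|_2\leq\|[y,x]\|_2=0$. So $M'\cap M^\omega$ is a factor.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{super}]
The factor $M_1$ is McDuff by \cite{Mc70}. The McDuff property is preserved by elementary equivalence \cite{FHS14}, so $M_2$ is McDuff too. The unitary group is a definable set in the theory of tracial von Neumann algebras, and $K$ is a universal constant. Hence the value of $\sigma$ depends only on the first-order theory. Proposition~\ref{sentence} gives $\sigma(M_2)=\sigma(M_1)=0$, and then shows that $M_2$ is super McDuff.
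\end{proof}

\end{document}
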